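\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mh}{\widehat{\mathcal{M}}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\catvar}{\mathsf{Var}}
\newcommand{\lead}[1]{\langle #1\rangle}
\DeclareMathOperator{\KO}{K_0}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\R}{R}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
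\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Varieties L-equivalent to rational varieties]{Varieties with infinite fundamental group that are L-equivalent to rational varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective complex surface, not of general type. We prove that $X$ is stably birational to a variety that is L-equivalent to a rational one if and only if $p_g(X)=0$ and $H_1(X,\bbZ)=0$. The same condition decides whether $X$ is stably birational to a smooth affine variety with the class of an affine space in the Grothendieck ring of varieties. Hence L-equivalence does not preserve stable rationality, rational connectedness or finiteness of the fundamental group. The proof starts from R\"okaeus's formula for the class of a quasi-split torus. From it we derive a relation between Severi--Brauer varieties of coprime index, and from that a relation between curves of genus one of coprime period.
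\end{abstract}

\maketitle

\section{Introduction}

Let $\KO(\catvar_k)$ be the Grothendieck ring of varieties over a field $k$ of characteristic zero, and let $\bbL$ be the class of the affine line. By the theorem of Larsen and Lunts \cite{LL}, the class of a smooth projective variety determines its stable birational type. Motivic integration, however, takes place in $\M_k=\KO(\catvar_k)[\bbL^{-1}]$ and in its completion $\Mh_k$. Since $\bbL$ is a zero divisor \cite{Bo}, one wants to know how much birational geometry is left in these rings. Following \cite{KS}, two connected smooth projective varieties are called \emph{L-equivalent} if they have the same class in $\M_k$.

Non-trivial L-equivalences are known between Calabi--Yau varieties \cite{Bo}, between K3 surfaces \cite{KS}, and between curves of genus one or elliptic surfaces of index five \cite{SZ}. In these examples the two varieties are derived equivalent and much alike. They leave open whether a variety L-equivalent to a rational one has to be stably rational, or at least rationally connected, or at least simply connected. In the same way one can ask whether a variety with the class of an affine space has to be stably rational. This is a case of the cut-and-paste question of \cite{LL}; see \cite{LiuS} for positive results on that question.

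R\"okaeus \cite{Ro} found his formula for the class of a quasi-split torus by guessing that an identity in cohomology lifts to $\KO(\catvar_k)$. We make a similar guess here, but with integral coefficients. Hodge numbers and Betti numbers modulo $p$ factor through $\M_{\bbC}$, so the geometric genus and the first homology of a surface give obstructions. Our main result is that, for surfaces not of general type, there are no others.

\begin{theorem}\label{main}
Let $X$ be a connected smooth projective complex surface, not of general type. The following are equivalent.
\begin{enumerate}
\item[(i)] $p_g(X)=0$ and $H_1(X,\bbZ)=0$.
\item[(ii)] Some smooth projective variety stably birational to $X$ is L-equivalent to a smooth projective rational variety.
\item[(iii)] Some connected smooth affine variety $U$ stably birational to $X$ satisfies $[U]=\bbL^{\dim U}\in\KO(\catvar_{\bbC})$.
\end{enumerate}
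\end{theorem}

\begin{corollary}\label{groups}
Let $m_1,\dots,m_r\geq2$ be pairwise coprime, where $r\geq2$. There is a smooth projective complex variety that is L-equivalent to a rational variety, is not rationally connected, and has fundamental group
\begin{equation}\label{orb}
\bigl\langle g_1,\dots,g_r\bigm| g_1^{m_1}=\dots=g_r^{m_r}=g_1\cdots g_r=1\bigr\rangle .
\end{equation}
\end{corollary}

For $(2,3,5)$ this group is $A_5$, and for $(2,3,7)$ it is an infinite Fuchsian group. We do not know whether Theorem \ref{main} holds for surfaces of general type.

The theorem rests on two relations, valid over every field of characteristic zero. If $P$ and $P'$ are Severi--Brauer varieties of coprime index then
\begin{equation}\label{rel1}
\bigl([P]-[\bbP^{\dim P}]\bigr)\bigl([P']-[\bbP^{\dim P'}]\bigr)=0\in\Mh_k .
\end{equation}
If $E$ is an elliptic curve and $\alpha,\beta\in H^1(k,E)$ have coprime orders, then the corresponding torsors satisfy
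\begin{equation}\label{rel2}
[C_{\alpha+\beta}]+[E]\equiv[C_\alpha]+[C_\beta]
\end{equation}
modulo elements of $\M_k$ of dimension at most zero.

Section \ref{review} fixes notation and states the results that we quote. In Section \ref{ideals} we attach to each prime $p$ an ideal $I_p$, and deduce from R\"okaeus's formula that $I_pI_q=0$ for $p\neq q$. The idea of multiplying relations between permutation lattices at two different primes, so as to obtain isomorphic tori, is due to Ganz \cite{Ga}. We know his argument from the account of Becerra and Lupercio \cite[\S2]{BL}. In those papers it is applied to abelian varieties and produces nilpotent and torsion classes. Proposition \ref{ganz} is a version of it.

In Section \ref{sb} we prove \eqref{rel1}, also for Weil restrictions of Severi--Brauer varieties. In Section \ref{genus} we find the class of a curve of genus one as a second order term in the class of a family of such Weil restrictions, and this gives \eqref{rel2}. For relations of a different kind between the Chow motives of Severi--Brauer varieties and of curves of genus one, see \cite{LSS}.

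Section \ref{lift} turns congruences modulo lower dimension into equalities, and Section \ref{surf} contains the proofs of Theorem \ref{main} and Corollary \ref{groups}.

\section{Review of some known facts}\label{review}

All fields have characteristic zero. A variety is a reduced separated scheme of finite type. A morphism that is bijective on $\overline{k}$-points is a piecewise isomorphism, so its source and target have the same class.

\subsection*{The dimension filtration}
Let $\M_k^{\leq d}\subset\M_k$ be the subgroup generated by the elements $\bbL^{-n}[X]$ with $\dim X-n\leq d$. The completion with respect to this filtration is $\Mh_k$. We put
$$\Q_k:=\M_k^{\leq0}/\M_k^{\leq-1}=\Mh_k^{\leq0}/\Mh_k^{\leq-1}.$$
If $X$ has irreducible components $X_i$, its \emph{leading term} is
$$\lead{X}:=\sum_i\bbL^{-\dim X_i}[X_i]\in\Q_k.$$
It depends only on the stable birational types of the $X_i$, and $\lead{X\times Y}=\lead{X}\lead{Y}$.

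\subsection*{Spreading out}
If $S$ is an integral variety then $\KO(\catvar_{k(S)})$ is the direct limit of the relative rings $\KO(\catvar_U)$, for $U\subset S$ open and dense \cite[Proposition 3.4]{NS}. By noetherian induction this gives the following.

\begin{lemma}\label{spread}
Let $S$ be a $k$-variety and let $x\in\KO(\catvar_S)$. If the fibre $x_s$ vanishes for every point $s\in S$, then $x$ maps to zero in $\KO(\catvar_k)$. If $x_s\in\M_{k(s)}^{\leq d}$ for every $s$, then $x$ maps into $\M_k^{\leq d+\dim S}$.
\end{lemma}

It also gives, for every finitely generated extension $K/k$, an additive map $\tr_{K/k}\colon\Q_K\to\Q_k$. To define it, spread out over a small enough model $U$ of $K$, forget the map to $U$, and multiply by $\bbL^{-\dim U}$. Thus the leading term of an integral $K$-variety goes to that of a $k$-variety with the same function field. We have the projection formula $\tr_{K/k}(x_K\,y)=x\tr_{K/k}(y)$.

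\subsection*{Bittner's presentation}
By \cite{Bi}, $\KO(\catvar_k)$ is generated by the classes of smooth projective varieties, subject to the blow-up relations. We need two consequences. First, $\M_k$ has a ring involution $\mathbb{D}$ with $\mathbb{D}\bbL=\bbL^{-1}$ and $\mathbb{D}[Z]=\bbL^{-\dim Z}[Z]$ for $Z$ connected, smooth and projective. By resolution of singularities, $\mathbb{D}$ maps $\M_k^{\leq-1}$ into the image of $\bbL\cdot\KO(\catvar_k)$. Secondly, L-equivalent complex varieties have the same Hodge numbers, and the same Betti numbers with coefficients in $\bbF_p$.

\subsection*{The class of a torus}
Let $L$ be an \'etale $k$-algebra of dimension $n$, corresponding to the Galois set $S$. The torus $L^*$ of invertible elements in $L$ has character lattice $\bbZ[S]$. The main theorem of \cite{Ro} is that
\begin{equation}\label{rok}
[L^*]=\sum_{i=0}^n(-1)^i\lambda^i\bigl([\spec L]\bigr)\bbL^{n-i}=\bbL^n-[\spec L]\,\bbL^{n-1}+\cdots,
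\end{equation}
where all the coefficients are combinations of zero-dimensional varieties.

\subsection*{Elliptic surfaces}
Let $E$ be an elliptic curve over $K=\bbC(\bbP^1)$. For $\gamma$ in the torsion group $H^1(K,E)$, let $X_\gamma\to\bbP^1$ be the relatively minimal elliptic surface with generic fibre $C_\gamma$. The following facts can be found in \cite[Chapter V]{CD} and \cite[Chapters I and II]{FM}.
\begin{enumerate}
\item[(E1)] The number $\chi=\chi(X_\gamma,\OO)$ does not depend on $\gamma$.
\item[(E2)] The multiplicity of the fibre over $t$ is the order of the image of $\gamma$ in $H^1(K_t,E)$, where $K_t$ is the completion of $K$ at $t$.
\item[(E3)] If $F$ is a fibre and $m_1F_1,\dots,m_rF_r$ are the multiple fibres, then the canonical class is $(\chi-2)F+\sum(m_i-1)F_i$.
\item[(E4)] If $\chi>0$ then $\pi_1(X_\gamma)$ is the group \eqref{orb}.
\item[(E5)] Every sequence $m_1,\dots,m_r$ occurs for some surface with $\chi=1$.
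\end{enumerate}

\section{The ideals $I_p$ of $\Q_k$}\label{ideals}

We use \eqref{rok} through its second coefficient.

\begin{lemma}\label{lattice}
Let $f\colon Y\to B$ and $f'\colon Y'\to B$ be finite \'etale, with $B$ smooth. Suppose that $f_*\bbZ$ and $f'_*\bbZ$ define isomorphic Galois lattices at each generic point of $B$. Then $\lead{Y}=\lead{Y'}$.
\end{lemma}
\begin{proof}
We may assume that $B$ is integral, with function field $K$. Let $\spec L$ and $\spec L'$ be the generic fibres. The tori $L^*$ and $L'^*$ are isomorphic, so \eqref{rok} shows that $[\spec L]-[\spec L']\in\M_K^{\leq-1}$. Now apply $\tr_{K/k}$.
\end{proof}

\begin{definition}
Let $p$ be a prime. A \emph{$p$-pair} over $k$ consists of two finite \'etale maps $f\colon Y\to B$ and $f'\colon Y'\to B$ to a smooth quasi-projective variety, such that there is a homomorphism of \'etale sheaves $u\colon f_*\bbZ\to f'_*\bbZ$ that becomes an isomorphism when $p$ is inverted. Let $I_p(k)\subset\Q_k$ be the subgroup generated by the elements $\lead{Y}-\lead{Y'}$, for all $p$-pairs.
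\end{definition}

The product of a $p$-pair with a smooth affine variety is a $p$-pair, so $I_p(k)$ is an ideal. A $p$-pair over a finitely generated extension $K$ spreads out to one over $k$, so $\tr_{K/k}I_p(K)\subset I_p(k)$.

\begin{proposition}\label{ganz}
If $p\neq q$ then $I_p(k)\cdot I_q(k)=0$.
\end{proposition}
\begin{proof}
Let $(Y,Y')$ be a $p$-pair and $(Z,Z')$ a $q$-pair. At a generic point of the product of their bases we get maps of permutation lattices $u\colon M\to M'$ and $v\colon N\to N'$ for a finite Galois group $G$. They are invertible away from $p$ and $q$ respectively. The tensor product of these two complexes is
$$0\to M\otimes N\to(M'\otimes N)\oplus(M\otimes N')\to M'\otimes N'\to0.$$
It is exact when $p$ is inverted and when $q$ is inverted, hence it is exact. It splits, because $\Hom(M'\otimes N',M\otimes N)$ is a permutation lattice and so has trivial $H^1(G,-)$. Lemma \ref{lattice} now gives
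$$\lead{Y'\times Z}+\lead{Y\times Z'}=\lead{Y\times Z}+\lead{Y'\times Z'}.\qedhere$$
\end{proof}

\section{The classes of Severi--Brauer varieties of coprime index}\label{sb}

\subsection*{Definitions}
Let $L$ be an \'etale $k$-algebra and $A$ an Azumaya $L$-algebra. We say that a field extension $K/k$ \emph{splits} $A$ if $A\otimes_kK$ is trivial in $\Br(L\otimes_kK)$. Let $X_A:=\R_{L/k}\SB(A)$ be the Weil restriction of the Severi--Brauer scheme of $A$. Define $X_A^0$ in the same way from the matrix algebra of the same degree. Then $X_A$ has a $K$-point if and only if $K$ splits $A$, and in that case $X_A$ and $X_A^0$ are isomorphic over $K$.

The variety $X_A^0$ has an affine space as a dense open subset, so its class is a unit in $\Mh_k$. Put
$$\varepsilon_A:=[X_A]/[X_A^0]\in\Mh_k^{\leq0}.$$
Its image in $\Q_k$ is $e_A:=\lead{X_A}$. For a product of algebras we have $\varepsilon_{A\times B}=\varepsilon_A\varepsilon_B$. The next lemma extends the familiar relation $[P]^2=[P][\bbP^{\dim P}]$ for a Severi--Brauer variety $P$; see \cite{Ko} for the case of conics.

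\begin{lemma}\label{idem}
If every field that splits $A$ also splits $B$, then $\varepsilon_A\varepsilon_B=\varepsilon_A$. In particular $\varepsilon_A$ is idempotent, and it depends only on which fields split $A$.
\end{lemma}
\begin{proof}
Every residue field of $X_A$ splits $B$. Hence $[X_A\times X_B]=[X_A\times X_B^0]$ by Lemma \ref{spread}.
\end{proof}

We will show that $1-e_A\in I_p(k)$ whenever the class of $A$ is $p$-primary.

\subsection*{The case of a symbol}
Let $L$ be a field containing a primitive $p$th root of unity $\zeta$. For $a,b\in L^\times$, the symbol algebra $(a,b)$ is generated by $i$ and $j$, with $i^p=a$, $j^p=b$ and $ji=\zeta ij$.

\begin{lemma}\label{pair}
Let $A=(a,b)$. There is a $p$-pair over $L$ of the form
$$Y=Y_0\sqcup\dots\sqcup Y_p,\qquad Y'=Y'_0\sqcup\dots\sqcup Y'_p,$$
where $Y_0$ is stably birational to $\SB(A)$ and all the other components are rational.
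\end{lemma}
\begin{proof}
Let $G=\mu_p\times\mu_p$ act on $A$ by scaling $i$ and $j$. Let it act on $T=\spec L[s^{\pm1},t^{\pm1}]$ so that $si$ and $tj$ are invariant. Then $G$ acts freely on $Z=\SB(A)\times T$. Let $H_0,\dots,H_p$ be the subgroups of order $p$. Each non-trivial character of $G$ is trivial on exactly one of them. Using the idempotents of these subgroups in $\bbZ[1/p][G]$, we see that the lattices
$$\bbZ[G]\oplus\bbZ^p\qquad\text{and}\qquad\bigoplus_{\nu=0}^p\bbZ[G/H_\nu]$$
become isomorphic when $p$ is inverted. So we get a $p$-pair with base $Z/G$ by taking $Y_0=Z$, $Y_1=\dots=Y_p=Z/G$ and $Y'_\nu=Z/H_\nu$.

It remains to show that $Z/H$ is rational if $H\neq1$. By descent, $Z/H\to T/H$ is the Severi--Brauer scheme of $(A\otimes\OO(T))^H$. If $H=G$, the generic fibre of this algebra is $(as^p,bt^p)$ over $L(s^p,t^p)$. If $H=1\times\mu_p$, it is $(a,bt^p)$ over $L(s,t^p)$. Any other $H_\nu$ is brought to this form by one monomial substitution from $\mathrm{SL}_2(\bbZ)$, applied to both $(i,j)$ and $(s,t)$; this changes only $a$ and $b$.

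In each case the algebra has the form $(a',\tau)$ over $F(\tau)$, where $F/L$ is purely transcendental, $a'\in F$, and $\tau$ is transcendental over $F$. The Severi--Brauer variety of this cyclic algebra is birational to the hypersurface $\mathrm{N}(y)=\tau$, where $\mathrm{N}$ is the norm form of $F[x]/(x^p-a')$; see \cite[\S5.4]{GS}. Eliminating $\tau$, we find that its function field is that of $\bbA^p_F$.
\end{proof}

\begin{lemma}\label{symbol}
Let $L$ be an \'etale $k$-algebra whose factors contain the $p$th roots of unity. Suppose that $A$ is Brauer equivalent to a symbol algebra of degree $p$ over each factor. Then $1-e_A\in I_p(k)$.
\end{lemma}
\begin{proof}
We use induction on the largest degree of a factor of $L$, for all $k$ at once. Since $1-e_{A\times B}$ lies in the ideal generated by $1-e_A$ and $1-e_B$, we may assume that $L$ is a field. By Lemma \ref{idem} we may assume that $A$ is a symbol algebra.

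Apply $\R=\R_{L/k}$ to the $p$-pair of Lemma \ref{pair}. Over $\overline{k}$ the covers $\R Y$ and $\R Y'$ become the products of the conjugates of $Y$ and of $Y'$. The exterior tensor product of the conjugates of $u$ is Galois invariant. Hence $(\R Y,\R Y')$ is a $p$-pair over $k$.

The geometric components of $\R Y$ are indexed by the functions
$$\Hom_k(L,\overline{k})\to\{0,\dots,p\},$$
and so are those of $\R Y'$. The constant functions give the varieties $\R Y_\nu$ and $\R Y'_\nu$. Of these, $\R Y_0$ is stably birational to $X_A$ and the others are rational. The stabilizer of a non-constant function is not transitive on $\Hom_k(L,\overline{k})$. So each remaining component is a variety over a finite extension $k_l/k$ for which $L\otimes_kk_l$ is not a field. Writing $\eta=1-e_A$, we conclude that
$$-\eta+\sum_l\tr_{k_l/k}(y_l)\in I_p(k)$$
for certain $y_l\in\Q_{k_l}$. Multiply this by the idempotent $\eta$. By the induction hypothesis $\eta_{k_l}\in I_p(k_l)$, so $\eta\tr_{k_l/k}(y_l)=\tr_{k_l/k}(\eta_{k_l}y_l)$ lies in $I_p(k)$. Hence so does $\eta$. When $L=k$ the sum is empty, which starts the induction.
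\end{proof}

\subsection*{The general case}

\begin{proposition}\label{primary}
If the order of $A$ in $\Br(L)$ is a power of $p$, then $1-e_A\in I_p(k)$.
\end{proposition}
\begin{proof}
Again we may assume that $L$ is a field. Choose a finite Galois extension of $L$ that contains the $p$th roots of unity and trivializes $A$. Let $L_0$ be the fixed field of a Sylow $p$-subgroup. Then $L_0$ contains the $p$th roots of unity, and the extension is reached by a tower $L_0\subset L_1\subset\dots\subset L_n$ of Kummer extensions of degree $p$. Put $A_i=A\otimes_LL_i$ and $e_i=e_{A_i}$.

Since $[L_0:L]$ is prime to $p$, the same fields split $A$ and $A_0$. So Lemma \ref{idem} gives $e_0=e_A$, $e_n=1$ and $e_ie_{i+1}=e_i$. Let $K$ be the function field of $X_{A_{i+1}}$. Then
$$e_{i+1}-e_i=e_{i+1}(1-e_i)=\tr_{K/k}\bigl((1-e_i)_K\bigr).$$
Over each factor of $L_i\otimes_kK$, the algebra $A_i\otimes_kK$ is trivialized by extracting one $p$th root. It is therefore Brauer equivalent to a symbol algebra \cite[\S4.7]{GS}. By Lemma \ref{symbol}, $e_{i+1}-e_i\in I_p(k)$. Summing over $i$ gives the result.
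\end{proof}

\begin{theorem}\label{coprime}
Let $A$ and $B$ be Azumaya algebras over \'etale $k$-algebras, whose Brauer classes have coprime orders. Then
$$(1-\varepsilon_A)(1-\varepsilon_B)=0\in\Mh_k.$$
\end{theorem}
\begin{proof}
By Lemma \ref{idem}, $e_A$ is the product of the idempotents of the primary components of $A$. So by Proposition \ref{primary}, $1-e_A$ lies in the sum of the $I_p(k)$ for $p$ dividing the order of $A$. The same holds for $B$. Hence $(1-e_A)(1-e_B)=0$ by Proposition \ref{ganz}. This means that $(1-\varepsilon_A)(1-\varepsilon_B)$ lies in $\Mh_k^{\leq-1}$. Being idempotent, it then lies in $\Mh_k^{\leq-N}$ for every $N$, so it is zero.
\end{proof}

When both algebras are central over $k$ this is \eqref{rel1}. It matters below that the theorem holds beyond the leading term.

\section{The class of a curve of genus one}\label{genus}

\subsection*{Definitions}
Let $C$ be a smooth projective geometrically connected curve of genus one over $k$, with Jacobian $E$. Let $\D$ be a line bundle on $C$ of degree $d\geq2$. The symmetric power $C^{(d)}$ maps to $E$ by $D\mapsto\D^{-1}(D)$. The fibre $P_\xi$ over a point $\xi$ is a Severi--Brauer variety of dimension $d-1$. Let $\Theta\subset C^{(d)}$ be the inverse image of $E[2]$.

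Let $\Pi=\Pi(C,\D)$ be the variety of unordered pairs $\{D_1,D_2\}$ of effective divisors of degree $d$ such that $\OO(D_1+D_2)\simeq\D^2$ and $D_1\not\sim D_2$. It maps to $B:=(E\setminus E[2])/\pm1$. The fibre of $E\setminus E[2]$ over $b\in B$ is a point $\xi\in E(L)$, where $L$ is a quadratic \'etale $k(b)$-algebra, and
\begin{equation}\label{fibre}
\Pi_b=\R_{L/k(b)}P_\xi.
\end{equation}
In particular $\Pi$ is geometrically irreducible of dimension $2d-1$. Let $\Pi^\circ\subset\Pi$ be the open subset where $D_1$ and $D_2$ are disjoint.

\subsection*{The class of $\Pi$}
We use the classical description of extensions of line bundles by secant spaces, as in \cite{LN}.

\begin{lemma}\label{secant}
The variety $\Pi$ is rational, and
$$[\Pi^\circ]+\bbL^{d-1}[\Theta]\equiv[\bbP^{2d-1}]\pmod{\M_k^{\leq2d-3}}.$$
\end{lemma}
\begin{proof}
Let $\bbP\simeq\bbP^{2d-1}$ be the space of lines in $\Ext^1(\D,\D^{-1})=H^1(C,\D^{-2})$. A geometric point $z$ of $\bbP$ gives a non-split extension
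$$0\to\D^{-1}\to\V_z\to\D\to0.$$
For an effective divisor $D$ of degree less than $2d$, let $\overline{D}\subset\bbP$ be the linear subspace defined by the kernel of $H^1(\D^{-2})\to H^1(\D^{-2}(D))$. This kernel is $H^0(\D^{-2}(D)|_D)$, so $\overline{D}$ has dimension $\deg D-1$. Moreover $z\in\overline{D}$ if and only if $\D(-D)\to\D$ lifts to $\V_z$. A line bundle of non-negative degree has no non-zero map to $\D^{-1}$. Hence the divisors $D$ of degree at most $d$ with $z\in\overline{D}$ correspond bijectively to the invertible subsheaves of $\V_z$ of non-negative degree.

Let $D_1$ and $D_2$ be disjoint of degree $d$, with $\OO(D_1+D_2)\simeq\D^2$. The surjection $\D(-D_1)\oplus\D(-D_2)\to\D$ has kernel $\D^{-1}$ and does not split, so it defines a point of $\overline{D}_1\cap\overline{D}_2$. If $z$ is any point of this intersection, the two liftings exhibit $\V_z$ as a push-out of that extension along a scalar. So the intersection is a single point. This defines a morphism $\Pi^\circ\to\bbP$. Note also that if $D_1\sim D_2$, then the point depends only on the pencil spanned by $D_1$ and $D_2$.

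Let $\Sigma=\{(D,z)\in\Theta\times\bbP:z\in\overline{D}\}$. It is the projectivization of a vector bundle of rank $d$ on $\Theta$. We study the morphism
$$\varphi\colon\Pi^\circ\sqcup\Sigma\to\bbP.$$
By Atiyah's classification \cite{At}, one of the following holds for each $z$, with $\xi$ a line bundle of degree zero.
\begin{enumerate}
\item[(a)] $\V_z$ is unstable. Then $z\in\overline{D}$ for some $D$ of degree $d-1$. Such points form a set of dimension at most $2d-3$.
\item[(b)] $\V_z\simeq\xi\oplus\xi$ with $\xi^2\simeq\OO$. Then $z$ is the point of a pencil in $|\D\otimes\xi|$. Such points form a set of dimension at most $2d-4$.
\item[(c)] $\V_z$ is a non-split extension of $\xi$ by $\xi$, with $\xi^2\simeq\OO$. Then exactly one $D$ of degree $d$ has $z\in\overline{D}$, and $D\in\Theta$.
\item[(d)] $\V_z\simeq\xi\oplus\xi^{-1}$ with $\xi^2\not\simeq\OO$. Then exactly two divisors of degree $d$ have this property. They are disjoint since $\V_z\to\D$ is surjective, and they form a point of $\Pi^\circ$.
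\end{enumerate}
Let $W$ be the closure of the set of points of types (a) and (b). It is defined over $k$ and has dimension at most $2d-3$. Over $\bbP\setminus W$ the map $\varphi$ is bijective on geometric points. On $\Pi^\circ$ it is injective, with image the set of points of type (d). Since $\dim\Sigma=2d-2$, it follows that $\Pi^\circ\to\bbP$ is birational.

It remains to see that $\dim\varphi^{-1}(W)\leq2d-3$. The four geometric components of $\Sigma$ are proper of dimension $2d-2$. So it suffices to find, on each of them, a fibre of $\varphi$ consisting of one point. Fix $D\in\Theta$, and let $D'\sim D$ be different from $D$. If $D'$ is disjoint from $D$, then $\overline{D}\cap\overline{D'}$ is the point of a pencil through $D$, and these pencils form a $\bbP^{d-2}$. Otherwise the least common multiple of $D$ and $D'$ has degree less than $2d$, so $\overline{D}\cap\overline{D'}=\overline{\gcd(D,D')}$. This is one of finitely many proper subspaces of $\overline{D}$. Hence a general point of $\overline{D}\simeq\bbP^{d-1}$ lies on no $\overline{D'}$, as required.
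\end{proof}

\begin{proposition}\label{second}
If $d\geq3$ then
$$[\Pi]\equiv[\bbP^{2d-1}]-\bbL^{d-1}[\Theta]+\bbL^{2d-3}[C]\pmod{\M_k^{\leq2d-3}}.$$
\end{proposition}
\begin{proof}
Let $\Delta$ be the variety of pairs $(x,\{D_1,D_2\})\in C\times\Pi$ with $x$ in both $D_1$ and $D_2$. Subtracting $x$ identifies the fibre of $\Delta$ over $x\in C$ with $\Pi(C_{k(x)},\D(-x))$. By Lemma \ref{secant} this fibre is rational of dimension $2d-3$. So $[\Delta]\equiv\bbL^{2d-3}[C]$ by Lemma \ref{spread}.

The map $\Delta\to\Pi\setminus\Pi^\circ$ is surjective, and it is bijective over the locus where $\gcd(D_1,D_2)$ has degree one. The rest of $\Delta$ meets the fibre over each $x$ in the complement of $\Pi^\circ(C_{k(x)},\D(-x))$, so it has dimension at most $2d-3$. Hence $[\Pi]-[\Pi^\circ]\equiv[\Delta]$, and the result follows from Lemma \ref{secant}.
\end{proof}

\subsection*{Torsors of coprime order}
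Let $C=C_\gamma$ be the torsor with class $\gamma\in H^1(k,E)$, and let $\xi\in E(K)$ for some extension $K/k$. Since $\D$ is a line bundle on $C$ itself, the Brauer class of $P_\xi$ is the obstruction to representing $\xi$ by a line bundle on $C_K$. Up to a fixed sign this is the Tate pairing of $\xi$ and $\gamma$; see \cite{Li}. Explicitly, $\xi$ defines an extension of $E$ by $\Gm$. Lifting a cocycle for $\gamma$ to this extension gives isomorphisms between the conjugates of the line bundle on $C_{\overline{K}}$. Their failure to be a descent datum is the image of $\gamma$ under the connecting map $H^1(K,E)\to\Br(K)$. In particular, the class of $P_\xi$ is additive in $\gamma$.

We can now prove \eqref{rel2}.

\begin{theorem}\label{additive}
Let $E$ be an elliptic curve over $k$, and let $\alpha,\beta\in H^1(k,E)$ have coprime orders. Then
$$\lead{C_{\alpha+\beta}}+\lead{E}=\lead{C_\alpha}+\lead{C_\beta}\in\Q_k.$$
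\end{theorem}
\begin{proof}
Choose line bundles of the same degree $d\geq3$ on the four curves, and form $\Pi_\gamma$ and $\Theta_\gamma$ for $\gamma=0,\alpha,\beta,\alpha+\beta$. For a quantity $x_\gamma$ write $\delta x=x_{\alpha+\beta}-x_\alpha-x_\beta+x_0$.

Let $b\in B$. By \eqref{fibre}, the fibre of $\Pi_\gamma$ over $b$ is $X_{A_\gamma}$, where $A_\gamma$ is an Azumaya $L$-algebra of degree $d$ whose class is additive in $\gamma$. So $A_0$ is trivial, $A_\alpha$ and $A_\beta$ have coprime orders, and a field splits $A_{\alpha+\beta}$ if and only if it splits both. The variety $X^0$ is the same for the four algebras. By Lemma \ref{idem} and Theorem \ref{coprime},
$$\delta[\Pi_b]=[X^0](1-\varepsilon_{A_\alpha})(1-\varepsilon_{A_\beta})=0\in\Mh_{k(b)}.$$
Thus $\delta[\Pi_b]$ lies in every step of the dimension filtration. By Lemma \ref{spread}, so does $\delta[\Pi]$. The same argument at the points of $E[2]$ applies to $\delta[\Theta]$. Proposition \ref{second} now shows that $\bbL^{2d-3}\delta[C]\in\M_k^{\leq2d-3}$, that is, $\bbL^{-1}\delta[C]\in\M_k^{\leq-1}$.
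\end{proof}

\section{From leading terms to equalities}\label{lift}

In the two propositions of this section, $X$ is a connected smooth projective complex variety with $\lead{X}=1\in\Q_{\bbC}$.

\subsection*{Projective varieties}

\begin{proposition}\label{proj}
Let $n=\dim X$. For large $N$ there are blow-ups of $X\times\bbP^{N-n}$ and of $\bbP^N$, along smooth centres, that are L-equivalent.
\end{proposition}
\begin{proof}
Apply $\mathbb{D}$ to $\bbL^{-n}[X]-1\in\M_{\bbC}^{\leq-1}$. We get
$$[X]-1=\sum_jc_j\,\bbL\,[W_j]\in\M_{\bbC},$$
where $c_j\in\bbZ$ and $W_j$ is connected, smooth and projective, of dimension $d_j$ say. Adding to this equation $\bbL^N$ times its dual gives
$$(1+\bbL^{N-n})[X]-(1+\bbL^N)=\sum_jc_j\,(\bbL+\bbL^{N-d_j-1})[W_j].$$
Put $\beta_c=\bbL+\dots+\bbL^{c-1}$. Blowing up a smooth centre $W$ of codimension $c$ adds $\beta_c[W]$ to the class. For $c\geq3$ we have
$$1+\bbL^c=[\bbP^c]-\beta_c,\qquad\bbL+\bbL^{c-1}=2\beta_c-[\bbP^1]\beta_{c-1}.$$
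Substituting, and moving negative terms to the other side, we obtain
$$[X\times\bbP^{N-n}]+\sum_{W\in\mathcal{W}}\beta_{N-\dim W}[W]=[\bbP^N]+\sum_{W\in\mathcal{W}'}\beta_{N-\dim W}[W].$$
Here $\mathcal{W}$ and $\mathcal{W}'$ are finite lists that do not depend on $N$. Their members are copies of $X$, the point, the $W_j$ and the $W_j\times\bbP^1$. For large $N$ the disjoint union of either list embeds in $\bbP^{N-n}$, hence in $X\times\bbP^{N-n}$ and in $\bbP^N$. The two sides are then the classes of the two blow-ups.
\end{proof}

\subsection*{Affine varieties}
Write $\mathrm{K}^{<m}\subset\KO(\catvar_{\bbC})$ for the span of the varieties of dimension less than $m$.

\begin{lemma}\label{place}
Let $V\subset\bbA^m$ be open and dense. Every variety of dimension less than $m$ is piecewise isomorphic to a constructible subset of $V$. For every $c\in\mathrm{K}^{<m}$ we can write $[V]+c=[V']+[Z]$, where $V'\subset V$ is a dense affine open subset and $Z$ is a variety of dimension less than $m$.
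\end{lemma}
\begin{proof}
An integral variety of dimension less than $m$ is birational to a subvariety of $\bbA^m$, and after a translation this subvariety meets $V$. So a dense open subset embeds in $V$. Remove its closure from $V$ and continue by noetherian induction. For the second claim write $c=[Z_+]-[Z_-]$, with $Z_-$ placed in $V$. Choose $V'$ disjoint from $Z_-$, and let $Z$ be the disjoint union of $Z_+$ and the pieces of $V\setminus(V'\cup Z_-)$.
\end{proof}

\begin{proposition}\label{aff}
There is a connected smooth affine variety $U$, stably birational to $X$, such that $[U]=\bbL^{\dim U}\in\KO(\catvar_{\bbC})$.
\end{proposition}
\begin{proof}
Let $X_1$ be the product of a dense affine open subset of $X$ with an affine space, and let $n=\dim X_1$. If the affine space is large enough, the hypothesis gives $[X_1]=\bbL^n-y$ in $\KO(\catvar_{\bbC})$, with $y\in\mathrm{K}^{<n}$. Put $m=n^2$. Factoring $\bbL^{n(n+1)}-y^{n+1}$ we get
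$$\bbL^{n+m}=[X_1](\bbL^m+a)+b,\qquad a=\sum_{i=1}^n\bbL^{n(n-i)}y^i,\quad b=y^{n+1},$$
and both $a$ and $b$ lie in $\mathrm{K}^{<m}$. By Lemma \ref{place} we may write $\bbL^m+a=[V]+[Z]$ and then $[V]+b=[V']+[Z']$. We may also regard $Z$ and $Z'$ as disjoint constructible subsets of $V'$. Fix a closed point $x\in X_1$ and put
$$T=X_1\times V,\qquad F=\{x\}\times(V\setminus V'),\qquad S=(X_1\times Z)\cup(\{x\}\times Z').$$
Then $T$ is smooth and affine. The subsets $F$ and $S$ are disjoint and nowhere dense, $F$ is closed, and
$$\bbL^{n+m}=[T]-[F]+[S].$$

We remove $F$ and double $S$ by equations of Danielewski type. If $F$ is defined by functions $h_i$, take the hypersurface $\sum y_ih_i=1$ in an affine space over $T$. Its fibres are empty over $F$ and are affine spaces elsewhere. Next cut $S$ into disjoint pieces of the form $\{f_1=\dots=f_r=0,\ g\neq0\}$. For each piece take the hypersurface
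$$y_1f_1+\dots+y_rf_r=z(gz-1)$$
in $T\times\bbA^{r+1}$. Its fibre is $\bbA^r\sqcup\bbA^r$ over a point of the piece, and $\bbA^r$ over any other point.

Let $U$ be the fibre product over $T$ of all these hypersurfaces. Each is smooth over $T$, so $U$ is affine and smooth over $T$, of relative dimension $\rho$ say. Its generic fibre is $\bbA^\rho$, so $U$ is connected and stably birational to $X$. By Lemma \ref{spread},
$$[U]=\bbL^\rho\bigl([T]-[F]+[S]\bigr)=\bbL^{n+m+\rho}.\qedhere$$
\end{proof}

\begin{remark}
Duality also lifts \eqref{rel1} to a statement about $\KO(\catvar_k)$. Suppose that $P$ and $P'$ are non-split Severi--Brauer varieties of coprime index, which exist for instance when $k=\mathbb{Q}$. Applying $\mathbb{D}$ to $(1-\lead{P})(1-\lead{P'})=0$, we find $x\in\KO(\catvar_k)$ that is killed by a power of $\bbL$ and is congruent to $(1-[P])(1-[P'])$ modulo $\bbL$. Then $x^2-x$ is both a multiple of $\bbL$ and killed by a power of $\bbL$, so it is nilpotent. Hence $x\bbZ[x]$ contains an idempotent congruent to $x$ modulo $\bbL$. It is non-zero by the theorem of Larsen and Lunts, since $P$, $P'$ and $P\times P'$ have no rational points. So inverting $\bbL$ kills a non-zero direct factor of the ring $\KO(\catvar_k)$.
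\end{remark}

\section{The classes of surfaces}\label{surf}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (i). We show that $\lead{X}=1$, which gives (ii) and (iii) by Propositions \ref{proj} and \ref{aff}. We may assume that $X$ is minimal. We have $p_g=q=0$, and an Enriques surface has $H_1\neq0$. So by the classification of surfaces, $X$ is either rational or of Kodaira dimension one. In the first case we are done. In the second, $X$ is elliptic over $\bbP^1$ with $\chi=1$. Write $X=X_\gamma$, where $\gamma\in H^1(K,E)$ and $K=\bbC(\bbP^1)$.

If a prime $p$ divided two of the multiplicities $m_i$, then the group \eqref{orb} would have $\bbZ/p$ as a quotient. By (E4), the $m_i$ are therefore pairwise coprime. Let $\gamma=\sum_p\gamma_p$ be the primary decomposition. By (E2) the multiplicities of $X_{\gamma_p}$ are the $p$-parts of the $m_i$, so $X_{\gamma_p}$ has at most one multiple fibre. By (E1) and (E3) its canonical class is $-F$ or $-F_1$, so all its plurigenera vanish. Since $\chi=1$ it also has $q=0$. Hence $X_{\gamma_p}$ is rational, by Castelnuovo's criterion. The same argument shows that $X_0$ is rational.

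Theorem \ref{additive} and induction on the number of primes give
$$\lead{C_\gamma}-\lead{E}=\sum_p\bigl(\lead{C_{\gamma_p}}-\lead{E}\bigr)\in\Q_K.$$
Applying $\tr_{K/\bbC}$ we get
$$\lead{X}-1=\sum_p\bigl(\lead{X_{\gamma_p}}-\lead{X_0}\bigr)=0.$$

Next, (iii) implies that $\lead{X}=\lead{U}=1$, and hence implies (ii). Finally assume (ii), and let $X'$ be the variety stably birational to $X$. It has the Hodge numbers and the Betti numbers modulo $p$ of a rational variety. So $h^{2,0}(X')=0$, and $H^1(X',\bbF_p)=0$ for every $p$. Both are stable birational invariants, and (i) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{groups}]
By (E5) there is an elliptic surface $X\to\bbP^1$ with $\chi=1$ and multiplicities $m_1,\dots,m_r$. By (E4) its fundamental group is \eqref{orb}, which is perfect since the $m_i$ are pairwise coprime. So $H_1(X,\bbZ)=0$, and $\chi=1$ gives $p_g=0$. By Theorem \ref{main}, some smooth projective $X'$ stably birational to $X$ is L-equivalent to a rational variety, and $\pi_1(X')\simeq\pi_1(X)$. Since $\sum(1-1/m_i)\geq\frac12+\frac23>1$, (E3) shows that $X$ has Kodaira dimension one. As $X'$ times a projective space dominates $X$, the variety $X'$ is not rationally connected.
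\end{proof}

\end{document}
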